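\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem*{result}{Main Result}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Welfare}{\mathsf{Welfare}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mech}{\textnormal{\texttt{CatalogMechanism}}}

\title{Efficient Deterministic Mechanisms for Subadditive Combinatorial\\ Auctions with a Known Top Bidder: Below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

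\begin{abstract}
We give a deterministic truthful mechanism for combinatorial auctions with $n$ subadditive bidders and $m$ items. It runs in polynomial time with value and demand queries, and it is told the identity of one bidder. If this bidder has the highest value for the grand bundle, the approximation ratio is $2^{O(\sqrt{\log m}\,\log\log m)}\log^6 n$, which is $m^{o(1)}$ for polynomially many bidders. In particular, this ratio holds on every instance in which all bidders value the grand bundle equally. The best known deterministic ratio was $O(\sqrt{m/\log m})$. When nothing is known about the bidders, one fair coin gives the same ratio in expectation.
\end{abstract}

\section{Introduction}

A combinatorial auction divides a set $M$ of $m$ items among $n$ bidders. Bidder $i$ has a private valuation $v_i$ on bundles, and the goal is an allocation $(A_i)$ of large \emph{welfare} $\sum_i v_i(A_i)$. We want mechanisms that are truthful and that run in $\mathrm{poly}(m,n)$ time given value and demand queries. The bidders in this paper are subadditive. Without incentives, a $2$-approximation is available for them~\cite{Feige}.

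Randomized truthful mechanisms have come close to this benchmark. Dobzinski~\cite{Dob07} obtained an $O(\log m\log\log m)$-approximation, and Assadi, Kesselheim and Singla~\cite{AKS} improved it to $O((\log\log m)^3)$. For the subclass of XOS bidders, Rubinstein and Singla~\cite{RS} recently reached $O(\log\log m)$. All of these mechanisms learn prices from a random sample of the bidders.

Deterministic mechanisms have hardly moved in twenty years, a gap pointed out at the end of~\cite{AKS}. The $O(\sqrt m)$-approximation of Dobzinski, Nisan and Schapira~\cite{DNS} stood until Qiu and Weinberg~\cite{QW} improved it to $O(\sqrt{m/\log m})$. Both mechanisms maximize welfare over a fixed range of allocations, and with polynomial communication that approach cannot beat $\Omega(\sqrt m/\log m)$~\cite{QW}. Can prices be learned efficiently without sampling?

\paragraph{Our Result.} We show that they can, once the mechanism knows one bidder who values the grand bundle highly.

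\begin{result}
Let $\alpha=2^{O(\sqrt{\log m}\,\log\log m)}\log^6 n$. There is a deterministic truthful mechanism for subadditive bidders that takes a designated bidder $h$ as input and uses polynomial time and polynomially many value and demand queries. For every $\rho\ge1$, it is a $\rho\alpha$-approximation on every instance with $v_h(M)\ge\max_i v_i(M)/\rho$.
\end{result}

Truthfulness does not depend on $h$ being well chosen. The result applies whenever the $n$ numbers $v_i(M)$ are public, exactly or within a factor $m^{o(1)}$, while the rest of each valuation is private. We are not aware of an earlier deterministic ratio of $m^{1/2-\Omega(1)}$ even when $v_i(M)=1$ for all $i$.

With no designated bidder, we get a deterministic $\alpha$-approximation whenever no bidder values the grand bundle above a $1/\alpha$ fraction of the optimum. On all instances we get a universally truthful $\alpha$-approximation that uses one random bit (Theorem~\ref{thm:final}). We do \emph{not} remove this last bit, so the deterministic problem with no information at all is not settled here.

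\paragraph{Our Techniques.} For subadditive bidders, selling all items at one well-chosen price gives a logarithmic approximation. Truthfulness requires each bidder's price to be computed from the other bidders, and on some instances these computations must disagree. Disagreement is costly: a few bidders who see a low price can take all the items needed by those who see a high one. We therefore allow several prices at once and keep them on disjoint sets of items.

The main step builds, for each bidder, a short \emph{catalog} of pairs (set of items, price) from the other valuations. Entries of any two catalogs are identical or have disjoint item sets, and one valuable entry occurs in every catalog. The construction rests on an election rule that finds a near-plurality winner among $q$ candidates, and under which changing a constant number of votes can produce only $\mathrm{polylog}(q)$ different winners. One class of prices takes the item sets that might have won. They are so few that another class can take the rest.

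A bidder cannot simply be shown her whole catalog. She might block a large bundle in one entry and then prefer a tiny bundle in another. So she is assigned a single entry, by a hat-guessing game in which some group of consecutive bidders is sure to guess an entry that suits it. Finally, the same elections cut $M$ into a few lots, and the designated bidder takes her favorite lot without disturbing any catalog.

\paragraph{Further Related Work.} Aggarwal et al.~\cite{AFGHIS} introduced hat guessing as a tool for derandomizing digital-goods auctions, where there is no supply constraint. The modular-sum strategy that we use is folklore. Rounding a statistic so that one bidder rarely changes it is the idea of consensus estimates~\cite{GH}. The closest relatives of our election rule are the Sperner labelings of Mirzakhani and Vondr\'ak~\cite{MV} and of Papaz and Joji\'c~\cite{PJ}. They produce a constant number of labels when one vote is added; we must tolerate several additions and deletions. The use of uniform prices for subadditive bidders comes from~\cite{Dob07,BBM}. For deterministic protocols in which honesty must be optimal against arbitrary contingent behavior of the others, Qiu~\cite{Qiu} proved a polynomial lower bound for XOS bidders with fully private valuations. We use the standard notion of truthfulness, stated below.

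\section{Preliminaries}

\paragraph{Notation.} Logarithms are binary. From now on $N=\{1,\dots,n\}$ is the set of bidders \emph{other than} the designated bidder $h$, ordered from left to right. For $B\subseteq N$, let $\OPT(B)$ be the optimal welfare of the bidders in $B$. This function is monotone, and $\OPT(B\cup B')\le\OPT(B)+\OPT(B')$. We write $\OPT$ for the optimum of all bidders including $h$, and $w=\max_{i\in N}v_i(M)$.

By adding worthless items and bidders with zero valuations, we assume that $n=2^\nu$ with $\nu\ge1$, and that $m=q^L$ with $q=2^L$ and $L\ge2$. Thus $L=\sqrt{\log m}$. The padding increases the input size only polynomially. All ties are broken by fixed rules.

\subsection{Subadditive Valuation Functions}

Valuations are monotone, satisfy $v(\emptyset)=0$, and are subadditive: $v(S\cup T)\le v(S)+v(T)$. A value query returns $v(S)$. A demand query gives item prices and returns a bundle maximizing value minus price. We only use queries that put a uniform price on some set of items and exclude the others by an infinite price.

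A deterministic mechanism is \emph{truthful} if, whatever valuations the other bidders answer according to, each bidder maximizes her utility by answering according to her own. A distribution over such mechanisms is \emph{universally truthful}.

A bundle $C$ is \emph{$p$-supported} for $v$ if $v(T)\ge p|T|$ for all $T\subseteq C$. A bundle $C$ demanded at the uniform price $p$ is $p$-supported, because $v(T)\ge v(C)-v(C\setminus T)\ge p|T|$.

\subsection{A Fixed-Price Auction}

In a \emph{fixed-price auction}, the bidders arrive in order, and each takes a demanded bundle from the remaining items at a common price per item.

\begin{observation}\label{obs:fpa}
Suppose that some participants have disjoint $p$-supported bundles $C_i$ among the items on sale. Then the fixed-price auction at price $p/2$ has welfare at least $\frac p2\sum_i|C_i|$.
\end{observation}
\begin{proof}
Let $Z$ be the set of sold items. The revenue is $\frac p2|Z|$. Bidder $i$ could have bought $C_i\setminus Z$, so her utility is at least $\frac p2|C_i\setminus Z|$. Welfare is revenue plus total utility.
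\end{proof}

\subsection{Good Uniform Prices}

The next lemma is a variant of the arguments in~\cite{Dob07,BBM}. Let $\gamma=8(\log m+2)^2$.

\begin{lemma}\label{lem:cert}
Given $B\subseteq N$, one can deterministically compute a power of two $p_B$ and disjoint $p_B$-supported bundles for the bidders of $B$, in polynomial time and by querying only these bidders, with the following property. If $C_B$ is the union of the bundles and $\val(B)=p_B|C_B|$, then
\[\OPT(B)/\gamma\le\val(B)\le\OPT(B).\]
\end{lemma}
\begin{proof}
The upper bound holds for any disjoint supported bundles. For the lower bound, assume $\OPT(B)>0$ and put $k=\log m+2$.

Consider any allocation $(S_i)$ of welfare $W>0$. Let $D_i(p)$ be the demand of $i$ within $S_i$ at price $p$, and let $u_i(p)$ be its utility. Then $u_i(p)-u_i(2p)\le p|D_i(p)|$. Sum this over the $k$ powers of two in $(W/4m,W]$. The smallest of them, $p_0$, is at most $W/2m$, and all utilities vanish at twice the largest. Hence
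\[\sum_p p\sum_i|D_i(p)|\ \ge\ \sum_iu_i(p_0)\ \ge\ W-p_0m\ \ge\ W/2.\]
So from $(S_i)$ we can extract a price $p$ and disjoint $p$-supported bundles of total price at least $W/2k$.

Apply this to an optimal allocation. By Observation~\ref{obs:fpa}, some fixed-price auction on $B$ has welfare at least $\OPT(B)/4k$. Its price is a power of two in $(w_B/8m,\,mw_B]$, where $w_B=\max_{i\in B}v_i(M)$. We simulate all of these auctions and apply the extraction to the best outcome.
\end{proof}

\section{The Catalog Mechanism}

We first give the election rule. We then define the voters, the catalogs, and the guessing game that selects one catalog entry for each bidder.

\subsection{Elections with Few Possible Winners}

\begin{lemma}\label{lem:rank}
To every vector $x\in\mathbb Z_{\ge0}^q$ of vote counts one can assign, in polynomial time, a function $\rank_x:[q]\to\mathbb Z_{\ge0}$ such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
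\item $|\rank_x(z)-\rank_y(z)|\le\|x-y\|_1$ for all $x,y$ and all candidates $z$;
\item for every integer $r\ge0$, at most $(L+1)^r$ candidates have rank at most $r$;
\item some candidate, the \emph{winner}, has rank $0$ and at least $\max_zx_z-L^2$ votes.
\end{enumerate}
\end{lemma}
\begin{proof}
Put the candidates at the leaves of a complete binary tree whose internal levels are numbered $1,\dots,L$. Level $d$ uses the rounded counts $\lfloor(x_z+d)/L\rfloor$. A node at level $d$ \emph{prefers} the child whose subtree has the larger maximum rounded count. Let $\rank_x(z)$ be the number of non-preferred steps on the path from the root to $z$.

Changing one count by one changes the rounded counts at exactly one level. It therefore affects at most one step of each path, which gives (i). A leaf is determined by the set of levels of its non-preferred steps, which gives (ii). In a preferred step, the largest true count in the current subtree drops by less than $L$, which gives (iii).
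\end{proof}

Let $c=2(L+1)^8$. Let $\cS$ be the family of residue classes in $[q]$ modulo the first $(2c+1)L$ primes, so that $|\cS|=L^{O(1)}$. This is a standard separating family.

\begin{observation}\label{obs:sep}
If $F\subseteq[q]$, $|F|\le2c+1$ and $z\notin F$, then some $S\in\cS$ contains $z$ and is disjoint from $F$.
\end{observation}
\begin{proof}
The positive integer $\prod_{z'\in F}|z-z'|$ is less than $2^{(2c+1)L}$, so one of the primes does not divide it.
\end{proof}

The remaining parameters are
\begin{gather*}
b=1+\lceil\log(L^2+1)\rceil,\qquad \lambda=2(2c+1+c|\cS|),\qquad H=\lambda^Lq^b,\\
G=L^2H^2,\qquad K=2^{b+3}H^2,\qquad R=2K(G+1)(2\nu+1),
\end{gather*}
and $\Lambda$, the least power of two greater than $\max\{6\nu\gamma R,\,16HR\}$. Note that
\begin{equation}\label{eq:size}
H=2^{O(L\log L)}\qquad\text{and}\qquad\Lambda=2^{O(L\log L)}\nu^2.
\end{equation}

\subsection{Groups, Committees and Views}

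A \emph{block} is a dyadic interval of $N$. Two blocks are nested or disjoint, and every interval is the disjoint union of its at most $2\nu$ maximal blocks. For each \emph{scale} $t\in\mathbb Z$, let $\tau_t=\Lambda^t$.

A block $B$ is \emph{$t$-heavy} if $\val(B)\ge\tau_t$. An inclusion-minimal $t$-heavy block is a \emph{$t$-group}. The \emph{class} of a $t$-group $B$ is the pair $(t\bmod2,\ell)$, where $\ell=\max\{0,\log(\tau_t/p_B)\}$. Since $p_B\ge\tau_t/m$, we have $\ell\le L^2$, and we write classes as binary strings of length $b$.

A \emph{$t$-committee} is an inclusion-minimal block containing at least $K$ $t$-groups. It contains fewer than $2K$ of them, since each of its halves contains fewer than $K$. The class $\kappa_Q$ of a $t$-committee $Q$ is the most frequent class among its $t$-groups. For $X\subseteq M$, let $\mu_Q(X)$ be the average of $|C_B\cap X|/|C_B|$ over the $t$-groups $B\subseteq Q$ of class $\kappa_Q$. Thus $\mu_Q$ is a probability measure on the items.

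At each scale the groups are disjoint, and so are the committees. Whether a block is a group or a committee, and all the data attached to it, depend only on the valuations inside the block. The \emph{view of bidder $i\in N$} consists of the groups and committees that do not contain $i$. It is therefore independent of $v_i$. The \emph{full view} consists of all groups and committees.

Fix a view, and let $n_t$ be its number of $t$-committees. The \emph{$t$-voters} are its leftmost $\min\{G,n_t\}$ $t$-committees. The \emph{penalty} of scale $t$ is
\[\pi_t=\max\Big\{0,\ G-n_t,\ \max_{s\ge t+2}n_s\Big\}.\]
If $\pi_t\le8$, then $n_t\ge G-8>8$, and so $\pi_s>8$ for all $s\le t-2$. Hence \emph{the scales of penalty at most $8$ lie among two consecutive integers}.

\subsection{Catalogs}

Put the items at the leaves of a complete $q$-ary tree of depth $L$, and identify each node with the set of items below it. A \emph{state} is a pair $(X,\sigma)$ of a node and a binary string of length at most $b$. Define
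\[\theta(X,\sigma)=\lambda^{-\mathrm{depth}(X)}\,q^{-|\sigma|}\ \ge\ 1/H.\]
A committee $Q$ \emph{backs} $(X,\sigma)$ if $\sigma$ is a prefix of $\kappa_Q$ and $\mu_Q(X)\ge\theta(X,\sigma)$.

Fix a view and a state $(X,\sigma)$ with $X$ internal and $|\sigma|<b$. For every scale $t$ we hold the following elections. Their candidates are the $q$ children of $X$, and a voter with no qualifying child abstains.
\begin{itemize}[itemsep=0pt]
\item In the \emph{main election}, each $t$-voter votes for the first child $Y$ such that it backs $(Y,\sigma)$.
\item In the \emph{$S$-election}, for $S\in\cS$, each $t$-voter votes for the first child $Y\in S$ such that it backs $(Y,\sigma0)$.
\end{itemize}
With the ranks of Lemma~\ref{lem:rank}, each child $Y$ gets two scores:
\begin{align*}
a(Y)&=\min_t\ \max\{\pi_t,\ \text{rank of $Y$ in the main election of scale $t$}\},\\
a'(Y)&=\min_{t,\,S}\ \max\{\pi_t,\ \text{rank of $Y$ in the $S$-election of scale $t$}\}.
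\end{align*}

\begin{observation}\label{obs:scores}
Fix a state. In every view, at most $c$ children have $a\le8$, and at most $c|\cS|$ children have $a'\le8$. Each score differs by at most $2$ between the full view and the view of any bidder.
\end{observation}
\begin{proof}
At most two scales have penalty at most $8$, so the first statement follows from Lemma~\ref{lem:rank}(ii). A bidder lies in at most one committee of each scale. Passing to her view therefore changes each penalty by at most $1$, and at each scale it removes at most one voter and adds at most one. Now apply Lemma~\ref{lem:rank}(i).
\end{proof}

Order all nodes by their value to $h$, breaking ties by a fixed order. Let $\Top(X)$ be the set of the $c+1$ best children of $X$, or of all children if there are fewer.

Each view \emph{labels} some nodes with strings, starting with the empty string $\varepsilon$ at the root. If an internal node $X$ has label $\sigma$ and $|\sigma|<b$, we compute the scores at the state $(X,\sigma)$. A child $Y$ of $X$ then gets the label
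\[
\begin{cases}
\sigma&\text{if }a(Y)\le2,\\
\sigma0&\text{if }a(Y)>6,\ a'(Y)\le2\text{ and }Y\notin\Top(X),\\
\sigma1&\text{if }a(Y)>6,\ a'(Y)>6\text{ and }Y\notin\Top(X).
\end{cases}
\]
No other nodes are labeled. The \emph{catalog} of the view lists, from left to right, the pairs $(X,\kappa)$ in which $X$ has a label $\kappa$ of the full length $b$.

A catalog has at most $H$ entries. Indeed, at most $c$ children of a node keep its label, and at most $q$ extend it. Since $c+1\le\lambda$, induction from the leaves shows that the subtree of a node of depth $d$ with label $\sigma$ holds at most $\lambda^{L-d}q^{b-|\sigma|}$ entries. We number the entries from $0$.

\paragraph{Lots for the designated bidder.} Call the root \emph{open}. Call a child $Y$ of an open node $X$ open if $a(Y)\le4$ at the state $(X,\varepsilon)$ in the full view. A \emph{lot} is a non-open child of an open node, or an open leaf. The lots partition $M$ and do not depend on $v_h$. There are at most $q\sum_{d<L}c^d\le H$ of them.

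\subsection{Guessing an Entry}

Fix a catalog and a scale $t$. A $t$-group $B$ \emph{fits} the entry $(X,\kappa)$ if its class is $\kappa$ and $|C_B\cap X|\ge|C_B|/2H$. It is \emph{useful} if it fits some entry, and its \emph{hat} is then the number of the first such entry.

For an integer $s\ge1$, the \emph{team} of $s$ is the set of the $H$ integers $s'$ with $s'\equiv s\pmod2$ and $\lceil s'/2H\rceil=\lceil s/2H\rceil$. Bidder $i$'s \emph{guess} is computed as follows.
\begin{enumerate}[itemsep=0pt]
\item List the useful $t$-groups that do not contain $i$. Say that $s-1$ of them lie to her left.
\item If the length of the list is congruent to $s$ modulo $2$, delete the first listed group to her right, if there is one.
\item Number the groups to her left $1,\dots,s-1$, and the remaining groups to her right $s+1,s+2,\dots$.
\item The guess is $\lfloor s/2\rfloor$ minus the sum of the hats of the numbered groups in the team of $s$, modulo $H$.
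\end{enumerate}
Step 2 is needed because the view of $i$ does not reveal whether she belongs to a useful group. For one of the two parities of $s$, the step resolves this correctly.

\subsection{The Mechanism}

The sales take place in \emph{markets}. For a node $X$, a scale $t$ and an integer $\ell$, the market $(X,t,\ell)$ is the following simulation. Two bidders are in the same \emph{segment} if they have equally many $t$-groups entirely to their left. All bidders of $N$ arrive in order. A bidder is \emph{admitted} if the bundles reserved so far by her own segment have total value, to their reservers, less than $\tau_{t-1}$. An admitted bidder \emph{reserves} her demand among the unreserved items of $X$, at the price $\tau_t2^{-\ell-1}$ per item. Other bidders reserve the empty set. A reservation blocks later bidders even if it never becomes a sale.

\begin{tcolorbox}[breakable]
\underline{$\mech(N,M,h)$}
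\begin{enumerate}[itemsep=2pt]
\item Apply Lemma~\ref{lem:cert} to every block, and find the groups and committees.
\item Give $h$ her best lot, free of charge.
\item For each $i\in N$:
\begin{enumerate}[itemsep=0pt,topsep=0pt]
\item Let $t$ be the largest scale such that a $t$-group lies entirely to the left of $i$.
\item Compute the catalog of $i$'s view, and her guess for this catalog and scale $t$.
\item Suppose that $\pi_t=0$ in her view, and that the guessed entry exists and has the form $(X,(t\bmod2,\ell))$. Then \emph{assign} $i$ to the market $(X,t,\ell)$. She receives her reservation in that market and pays its price.
\item Otherwise, or if $t$ does not exist, she receives and pays nothing.
\end{enumerate}
\end{enumerate}
\end{tcolorbox}

\begin{theorem}\label{thm:main}
For subadditive bidders and any $h$, \mech{} outputs a feasible allocation. It is deterministic, truthful and individually rational, and its payments are nonnegative. It uses polynomial time and polynomially many value and demand queries. If $v_h(M)\ge w/\rho$ for some $\rho\ge1$, then
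\[\Welfare\ \ge\ \frac{\OPT}{2\rho H\Lambda^3}.\]
\end{theorem}

By~\eqref{eq:size}, this gives the Main Result.

\section{The Analysis}

The welfare guarantee comes from the following proposition.

\begin{proposition}\label{prop:main}
If $w\le\OPT(N)/\Lambda^3$, then for every $v_h$ the bidders of $N$ receive total value at least $\OPT(N)/\Lambda^3$.
\end{proposition}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Incentives.} The lots do not depend on $h$'s answers, and she gets the best one for free. The market assigned to $i\in N$ is determined by her view and by $v_h$. Her admission to this market, and the items unreserved when she arrives, are determined by the bidders to her left. So she faces a set of items and a price that her answers cannot affect, and she receives her demand.

\emph{Feasibility within $N$.} Compare the views of two bidders. We claim that a node labeled in both views has the same label in both. By induction its parent does. The two views then compute scores at the same state, and by Observation~\ref{obs:scores} these differ by at most $4$. So no score is at most $2$ in one view and greater than $6$ in the other, which proves the claim.

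Now take an entry from each catalog, and suppose that their nodes intersect. The nodes are then nested, so the larger is labeled in both views, by the same string of length $b$. It has no labeled proper descendant in either view, and hence the entries are equal.

Thus two assigned bidders either buy from disjoint nodes or use the same entry. In the second case their scales have the same parity. Both scales have penalty at most $1$ in the full view, so they differ by at most $1$ and are therefore equal. The two bidders are in the same market, where reservations are disjoint.

\emph{Feasibility for $h$.} Let $(X,\kappa)$ be in some bidder's catalog. Let $Y$ be the first node with a nonempty label on the path from the root to $X$, and let $Z$ be its parent. In the bidder's view, the non-root nodes on the path to $Z$ have $a\le2$, and $Y$ has $a>6$. By Observation~\ref{obs:scores}, $Z$ is open and $Y$ is not, so $Y$ is a lot. Since $Y\notin\Top(Z)$, bidder $h$ ranks $c+1$ children of $Z$ above $Y$. At most $c$ of them are open, so one of them is a lot. Hence $h$ takes a lot other than $Y$, and that lot is disjoint from $X$.

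\emph{Efficiency.} There are $2n-1$ blocks and fewer than $2m$ nodes. Scores are only compared with numbers below $8$, so only scales of penalty at most $8$ matter. The only candidates are the largest $t$ with $n_t>8$ and the scale below it. The former has the form $\lfloor\log_\Lambda\val(B)\rfloor$ for a block $B$. Each view therefore needs $O(m|\cS|)$ elections. At most $n$ markets are simulated.

\emph{Welfare.} There are at most $H$ lots, so subadditivity gives $v_h(M)\le H\cdot\Welfare$. If $w\le\OPT(N)/\Lambda^3$, then $\OPT(N)\le\Lambda^3\cdot\Welfare$ by Proposition~\ref{prop:main}. Otherwise $\OPT(N)<\Lambda^3w\le\rho H\Lambda^3\cdot\Welfare$. The bound follows from $\OPT\le v_h(M)+\OPT(N)$.
\end{proof}

The proposition needs one counting lemma: an interval of large welfare contains many committees.

\begin{lemma}\label{lem:count}
Suppose that $w\le\tau_s$, and let $I\subseteq N$ be an interval containing at most $G$ $s$-committees. Then $I$ contains at most $R$ $s$-groups, and $\OPT(I)<\tau_{s+1}$.
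\end{lemma}
\begin{proof}
All groups and committees in this proof have scale $s$. Split $I$ into the committees that it contains and the maximal blocks of the at most $G+1$ remaining intervals. This gives at most $(G+1)(2\nu+1)$ pieces. A group cannot contain a committee, so every group in $I$ lies in one piece. A piece that is not a committee contains no committee, and hence contains fewer than $K$ groups. So every piece contains fewer than $2K$ groups, and $I$ contains at most $R$.

Next split $I$ into its groups and at most $2\nu(R+1)$ blocks containing no group. A block containing no group is not $s$-heavy, so its optimum is less than $\gamma\tau_s$. A group is either one bidder or the union of two halves that are not $s$-heavy, so its optimum is at most $2\gamma\tau_s$. Therefore
\[\OPT(I)\le\big(2R+2\nu(R+1)\big)\gamma\tau_s\le6\nu\gamma R\,\tau_s<\tau_{s+1}.\qedhere\]
\end{proof}

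\begin{proof}[Proof of Proposition~\ref{prop:main}]
Assume $\OPT(N)>0$, and choose $t$ with $\tau_{t+1}\le\OPT(N)<\tau_{t+2}$. Then
\[w\le\OPT(N)/\Lambda^3<\tau_{t-1},\]
and it suffices to find real sales of total value at least $\tau_{t-1}$.

By Lemma~\ref{lem:count}, there are more than $G$ $t$-committees. There are no groups of scale $t+2$ or higher. So every view has $\pi_t=0$ and exactly $G$ $t$-voters.

Every $t$-group $B$ has $p_B\le w<\tau_{t-1}$. Its class $(t\bmod2,\ell)$ therefore satisfies $p_B=\tau_t2^{-\ell}$, and $|C_B|\ge\tau_t/p_B>\Lambda>H$. Consequently
\begin{equation}\label{eq:atom}
\mu_Q(\{e\})<1/H\qquad\text{for every $t$-committee $Q$ and every item $e$.}
\end{equation}

We will find an entry common to all catalogs, then a committee whose members have the same catalog, and then a segment of this committee that guesses correctly. In the first claim, ``voter'' means a $t$-voter of the full view.

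\begin{claim}\label{cl:entry}
Some pair $(X^\star,\kappa^\star)$ is in the catalog of every bidder and is backed by at least two voters.
\end{claim}
\begin{proof}
Call a state $(X,\sigma)$ \emph{good} if $X$ has label $\sigma$ in every bidder's view and at least $G\,\theta(X,\sigma)^2$ voters back the state. The required number of voters is always at least $G/H^2=L^2\ge4$. The state $(M,\varepsilon)$ is good. It suffices to show that a good state $(X,\sigma)$ with $|\sigma|<b$ yields a good state at a child of $X$.

Write $\theta=\theta(X,\sigma)$ and $g=G\theta^2$. By~\eqref{eq:atom}, $X$ is not a leaf. Using the scores of the full view at $(X,\sigma)$, define two sets of children:
\[F_0=\{Y:a(Y)\le8\}\cup\Top(X),\qquad F=F_0\cup\{Y:a'(Y)\le8\}.\]
By Observation~\ref{obs:scores}, $|F_0|\le2c+1$ and $|F|\le\lambda/2$. Call a voter $Q$ that backs $(X,\sigma)$ \emph{spread} if $\mu_Q(Y)\ge\theta/(\lambda q)$ for some child $Y\notin F$.

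\emph{Case 1: at least $g/2$ of the backing voters are not spread.} Such a voter puts mass at most $\theta/\lambda\le\theta/2$ on the children outside $F$. It therefore puts mass at least $\theta/\lambda$ on some child in $F$, and on no child outside $F$. So it votes in the main election, for a child in $F$. Some child thus gets at least $g/\lambda\ge2g/\lambda^2$ votes. Since $g/\lambda^2\ge L^2$, the winner $Y$ gets at least $g/\lambda^2=G\,\theta(Y,\sigma)^2$ votes, all from voters backing $(Y,\sigma)$. We have $a(Y)=0$ in the full view, and hence $a(Y)\le2$ in every view. So $(Y,\sigma)$ is good.

\emph{Case 2: at least $g/2$ of the backing voters are spread.} Each of them backs a state $(Y,\sigma\beta)$, where $Y\notin F$ and $\beta$ is the next bit of its class. Some such state is backed by at least $g/4q$ voters. To be good, a state of this form needs $g'=g/(\lambda q)^2\ge L^2$ voters.

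Suppose that $\beta=1$. Both scores of $Y$ exceed $8$ in the full view, so they exceed $6$ in every view. Also $Y\notin\Top(X)$. Thus $(Y,\sigma1)$ is good.

Suppose that $\beta=0$. By Observation~\ref{obs:sep}, some $S\in\cS$ contains $Y$ and is disjoint from $F_0$. At least $g/4q$ votes are cast in the $S$-election, so some child gets at least $g/4q^2\ge2g'$ of them. The winner $Y'$ gets at least $2g'-L^2\ge g'$ votes. In particular $Y'\in S$, and so $Y'\notin F_0$. In every view we then have $a(Y')>6$, $a'(Y')\le2$ and $Y'\notin\Top(X)$. Thus $(Y',\sigma0)$ is good.
\end{proof}

Fix a voter $Q$ that backs $(X^\star,\kappa^\star)$ and is not the leftmost $t$-committee. Let $I$ be the interval from bidder $1$ to the last bidder of $Q$. It contains at most $G$ $t$-committees. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:prefix}
I\text{ contains at most $R$ $t$-groups, and }\OPT(I)<\tau_{t+1}.
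\end{equation}

\begin{claim}\label{cl:common}
All bidders in $Q$ have the same catalog.
\end{claim}
\begin{proof}
In any view, the scales above $t+1$ and below $t-1$ have penalty at least $G$, so they do not affect the catalog. We check that the other three scales have the same voters and penalties for all $i\in Q$.

At scale $t$, every $i\in Q$ sees exactly the committees other than $Q$. By~\eqref{eq:prefix}, no $(t+1)$-committee lies inside $Q$. Each one therefore contains $Q$ or is disjoint from it, and every $i\in Q$ sees exactly the disjoint ones.

The leftmost $t$-committee has optimum at least $\tau_t$. By Lemma~\ref{lem:count} at scale $t-1$, it contains more than $G$ $(t-1)$-committees. So the leftmost $G$ $(t-1)$-committees lie to the left of $Q$, and they are the $(t-1)$-voters for every $i\in Q$.

The penalties are $\pi_{t-1}=n_{t+1}$, $\pi_t=0$ and $\pi_{t+1}=\max\{0,G-n_{t+1}\}$, and $n_{t+1}$ is the same for all $i\in Q$.
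\end{proof}

From now on, usefulness and hats refer to this common catalog.

\begin{claim}\label{cl:hat}
There are a $t$-group $B\subseteq Q$ and an entry $(X,(t\bmod2,\ell))$ that it fits, such that every bidder in the segment containing $B$ is assigned to the market $(X,t,\ell)$.
\end{claim}
\begin{proof}
The number $\mu_Q(X^\star)\ge1/H$ is an average of at least $K/2^b$ numbers in $[0,1]$. At least a $1/2H$ fraction of them are at least $1/2H$. So at least $K/(2^{b+1}H)=4H$ groups in $Q$ fit $(X^\star,\kappa^\star)$, and these groups are useful.

List all useful $t$-groups of $N$ from left to right as $U_1,\dots,U_u$, with hats $y_1,\dots,y_u$. Those in $Q$ are consecutive. Since there are at least $4H$ of them, $Q$ contains $U_{2Hj},\dots,U_{2H(j+1)}$ for some $j\ge1$. Let $T$ be the team consisting of the integers in $(2Hj,\,2H(j+1)]$ that have the parity of $u$. The numbers $\lfloor s/2\rfloor$ for $s\in T$ are $H$ consecutive integers. So some $s\in T$ satisfies
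\[\lfloor s/2\rfloor\equiv\sum_{s'\in T}y_{s'}\pmod H.\]

Let $B=U_s$. Consider any bidder $i$ who comes after the last bidder of $U_{s-1}$ and not after the last bidder of $B$. This range lies in $Q$ and includes the whole segment containing $B$. The group $U_{s-1}$ is to her left, and by~\eqref{eq:prefix} no group of a higher scale is. So the mechanism uses scale $t$ for her, and $\pi_t=0$ in her view.

She has exactly $s-1$ useful groups to her left. If $i\in B$, her list has length $u-1\not\equiv s\pmod2$, and nothing is deleted. If $i\notin B$, her list has length $u\equiv s\pmod2$, and $B$ is deleted. In both cases every $U_{s'}$ with $s'\ne s$ receives the number $s'$. Her guess is therefore $y_s$, the number of an entry that $B$ fits.
\end{proof}

It remains to bound the value of this segment's reservations in the market $(X,t,\ell)$. By Claim~\ref{cl:hat}, all of them become sales. The market's price is $p_B/2$.

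Any segment reserves total value at most $\tau_{t-1}+w\le2\tau_{t-1}$. A reserved bundle is worth at least its price, so any segment reserves at most $4\tau_{t-1}/p_B$ items. By~\eqref{eq:prefix}, at most $R$ segments precede the one containing $B$. The number of items that they reserve is at most
\[\frac{4R\,\tau_{t-1}}{p_B}=\frac{4R}{\Lambda}\cdot\frac{\tau_t}{p_B}\le\frac{|C_B|}{4H}.\]
Since $|C_B\cap X|\ge|C_B|/2H$, at least $|C_B|/4H$ items of $C_B\cap X$ are unreserved when the segment of $B$ begins.

If some bidder of this segment is not admitted, then the segment has already reserved value at least $\tau_{t-1}$. Otherwise the segment runs a fixed-price auction at price $p_B/2$ on the unreserved items of $X$. Subsets of $p_B$-supported bundles are $p_B$-supported, so by Observation~\ref{obs:fpa} its welfare is at least
\[\frac{p_B}2\cdot\frac{|C_B|}{4H}\ \ge\ \frac{\tau_t}{8H}\ \ge\ \tau_{t-1}.\]
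This proves the proposition.
\end{proof}

\section{Removing the Designated Bidder}

The designated bidder matters only when one bidder's value is a noticeable fraction of the optimum. In that case selling the grand bundle is already a good approximation.

\begin{theorem}\label{thm:final}
For subadditive bidders about whom nothing is known, the following mechanisms exist. Both use polynomial time and polynomially many value and demand queries.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item A deterministic truthful mechanism with welfare at least $\OPT/\Lambda^3$ on every instance with $\max_iv_i(M)\le\OPT/\Lambda^3$.
\item A universally truthful mechanism that uses one fair coin and has expected welfare at least $\OPT/(2\Lambda^3)$ on every instance.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), let $N$ contain all the bidders, add a dummy bidder $h$ with the zero valuation, and run \mech. Proposition~\ref{prop:main} gives the bound.

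For (b), the coin chooses between the mechanism of (a) and a second-price auction for the grand bundle. Both are truthful. If the condition of (a) fails, the second-price auction has welfare $\max_iv_i(M)>\OPT/\Lambda^3$.
\end{proof}

\section{Concluding Remarks and Open Problems}

Up to a factor $m^{o(1)}\,\mathrm{polylog}(n)$, prices for subadditive bidders can be learned deterministically, truthfully and in polynomial time from demand queries. The only task left to randomness or outside information is that of serving one very large bidder.

The main open problem is to do this task deterministically too. Choosing $h$ by a second-price auction on the values $v_i(M)$ does not work. The winner receives only a lot, which may be worth less to her than the second-highest bid, and a lower payment would invite overbidding.

A second question is the right ratio. Our factor $2^{O(\sqrt{\log m}\log\log m)}$ arises from building the catalogs, and all other steps lose a polynomial in $H$, $\log m$ and $\log n$. It would be interesting to reach a polylogarithmic ratio in polynomial time, and to remove the dependence on $n$.

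\end{document}
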